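\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cf}{cf}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\res}{{\upharpoonright}}

\begin{document}

\title[Cotorsion pairs and Weak Vop\v{e}nka's Principle]{Completeness of cotorsion pairs is equivalent to Weak Vop\v{e}nka's Principle}
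\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Salce~\cite{Salce} asked whether every cotorsion pair of abelian groups is complete. Cox~\cite{Cox} showed that an affirmative answer, over all hereditary rings, is consistent relative to Vop\v{e}nka's Principle. We prove that every cotorsion pair over \emph{every} ring is complete if and only if Weak Vop\v{e}nka's Principle holds. For abelian groups, we show that an affirmative answer is equiconsistent with the much weaker principle ``Ord is subtle''. We also construct, in ZFC, a cotorsion pair that is not generated by a set, which answers a question of Trlifaj.
\end{abstract}

\maketitle

\section{Introduction}\label{sec_Intro}

Given a class $\cC$ of modules over a ring $R$, write
\[
{}^\perp\cC=\{X : \Ext^1_R(X,C)=0 \text{ for all } C\in\cC\},\qquad
\cC^\perp=\{X : \Ext^1_R(C,X)=0 \text{ for all } C\in\cC\}.
\]
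Two classes form a \textbf{cotorsion pair} $(\cA,\cB)$ when $\cA={}^\perp\cB$ and $\cB=\cA^\perp$. The pair is \textbf{complete} when each module $Y$ fits into an exact sequence
\[
0\longrightarrow B\longrightarrow A\longrightarrow Y\longrightarrow 0
\]
with $A\in\cA$ and $B\in\cB$. In that case $\cA$ is \textbf{precovering}: for each $Y$ there is a map $A\to Y$ with $A\in\cA$ (an \emph{$\cA$-precover}) through which all maps from members of $\cA$ to $Y$ factor.

\textbf{Salce's Problem} \cite{Salce} asks whether all cotorsion pairs of abelian groups are complete, and the \textbf{General Salce Problem} asks the same over arbitrary rings. Eklof--Trlifaj~\cite{ET01} proved that pairs generated by a set are complete, while Eklof--Shelah~\cite{ES} forced an incomplete pair of abelian groups. Cox~\cite{Cox} proved that Vop\v{e}nka's Principle (VP), together with $\Diamond$ on all stationary sets, implies that $(\cA,\cB)$ is generated and cogenerated by a set whenever each ${}^\perp B$ with $B\in\cB$ is closed under elementary submodules. This covers all pairs over hereditary rings. He left three questions open \cite[Section 5]{Cox}: whether ZFC provides an incomplete pair over some ring, whether ZFC provides a pair not generated by a set, and whether large cardinals are needed for abelian groups. We answer all three. The main theorem is:

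\begin{theorem}\label{thm_Main}
The following are equivalent.
\begin{enumerate}
\item\label{main_WVP} Weak Vop\v{e}nka's Principle (WVP).
\item\label{main_Complete} Every cotorsion pair, over every ring, is complete.
\item\label{main_Precover} Every class of the form ${}^\perp\cC$, over every ring, is precovering.
\end{enumerate}
In fact, there is a single ring of cardinality $2^{\aleph_0}$ over which \eqref{main_Precover} already implies WVP.
\end{theorem}

\noindent WVP is due to Ad\'amek--Rosick\'y--Trnkov\'a~\cite{ART}, and says that $\Ord^{\mathrm{op}}$ has no full embedding into the category of graphs. It follows from VP. Wilson~\cite{Wilson} proved it equivalent to ``Ord is Woodin'', so its consistency strength is below one Woodin cardinal, and far below one supercompact. Compared with the completeness result of \cite{Cox}, Theorem~\ref{thm_Main} therefore drops both the closure hypothesis and $\Diamond$, and replaces VP by an optimal assumption. Since WVP fails in $L$, we obtain:

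\begin{corollary}
The General Salce Problem has a negative answer in $L$. An affirmative answer is consistent with ZFC if and only if ``Ord is Woodin'' is.
\end{corollary}

WVP was already known to yield preenvelopes for classes closed under products and summands (see \cite{AR} and \cite{Wilson}). That does not give completeness, because it says nothing about the cokernel of the preenvelope. WVP is also known to be equivalent to the existence of various localizations, by Prze\'zdziecki~\cite{Prz} and Casacuberta--Guti\'errez~\cite{CG}.

The proof of Theorem~\ref{thm_Main} has two main ingredients. The first is a construction dual to that of Eklof--Trlifaj. We kill extensions along an inverse system, and use an elementary embedding to see that the process stops.\footnote{The large cardinal notions are defined in Section~\ref{sec_Prelims}.}

\begin{theorem}\label{thm_Strong}
Let $\cC$ be a class of $R$-modules, $Y$ an $R$-module, and $\kappa$ a cardinal with $R,Y\in V_\kappa$. Suppose that either
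\begin{enumerate}[label=(\alph*)]
\item $\kappa$ is $\cC$-strong; or
\item $\kappa$ is $(\kappa+2)$-strong and $\cC\subseteq V_\kappa$.
\end{enumerate}
Then there is an exact sequence $0\to B\to A\to Y\to 0$ with $A\in{}^\perp\cC$, $B\in({}^\perp\cC)^\perp$, and $|A|\le 2^\kappa$.
\end{theorem}

\begin{corollary}\label{cor_Cogen}
If there is a proper class of cardinals $\kappa$ that are $(\kappa+2)$-strong, then every cotorsion pair cogenerated by a set is complete.
\end{corollary}

\noindent In \cite{Cox} this conclusion was derived from a proper class of supercompact cardinals, and only for pairs whose left class is closed under direct limits.

The second ingredient is a ZFC construction of large modules $Z$ such that $\Hom(Z,B)=\Ext^1(Z,B)=0$ for all small members $B$ of a class that is closed under transfinite extensions. These modules let us convert a counterexample to WVP into an incomplete cotorsion pair. They also answer the question of Trlifaj recorded in \cite[Section 5]{Cox}:

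\begin{theorem}\label{thm_NotGenerated}
In ZFC, there is a cotorsion pair $(\cA,\cB)$, over a ring of cardinality $\aleph_1$ and global dimension~$2$, that is not generated by a set. Moreover, for every cardinal $\mu$ there is a nonzero $A\in\cA$ such that $A/U\notin\cA$ for all nonzero submodules $U\subseteq A$ of size at most $\mu$.\footnote{So $\cA$ is not even a Kaplansky class.}
\end{theorem}

\noindent Thus Cox's theorem on generation by a set cannot be extended from global dimension $1$ to global dimension~$2$, and ``complete'' cannot be replaced by ``generated by a set'' in Theorem~\ref{thm_Main}.

We also determine the exact consistency strength of the original problem, and of the conclusions in \cite{Cox}.

\begin{theorem}\label{thm_Subtle}
The following are equiconsistent over ZFC.
\begin{enumerate}
\item\label{sub_Subtle} Ord is subtle.
\item\label{sub_Cox} Whenever $\cC$ is a class of modules over a ring, and ${}^\perp C$ is closed under elementary submodules for all $C\in\cC$, the cotorsion pair cogenerated by $\cC$ is generated by a set, and is cogenerated by a subset of~$\cC$.
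\item\label{sub_Salce} Every cotorsion pair of abelian groups is complete.
\item\label{sub_Cogen} Every class $\cC$ of abelian groups has a subset $\cC_0$ with ${}^\perp\cC={}^\perp\cC_0$.
\end{enumerate}
\end{theorem}

\noindent ``Ord is subtle'' is a small large cardinal principle that relativizes to $L$. So an affirmative answer to Salce's Problem does need large cardinals, but much smaller ones than the general problem.

Section~\ref{sec_Prelims} collects the results we quote. Sections~\ref{sec_Strong} and~\ref{sec_NotGenerated} prove Theorems~\ref{thm_Strong} and~\ref{thm_NotGenerated}, and Section~\ref{sec_Main} builds on both to prove Theorem~\ref{thm_Main}. Section~\ref{sec_Subtle}, which can be read directly after Section~\ref{sec_Prelims}, proves Theorem~\ref{thm_Subtle}. Section~\ref{sec_Open} lists consequences and questions, and Appendix~\ref{app_Antichain} contains a combinatorial lemma about subtlety.

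\section{Preliminaries}\label{sec_Prelims}

We follow Jech~\cite{Jech} for set theory and G\"obel--Trlifaj~\cite{GT} for modules. Modules are left modules over unital rings. We work in ZFC, classes are definable with parameters, and statements about all classes are schemes.\footnote{The proof of Theorem~\ref{thm_Main} works equally well in G\"odel--Bernays set theory with choice for sets.}

The cotorsion pair \textbf{generated} by $\cC$ is $({}^\perp(\cC^\perp),\cC^\perp)$, and the pair \textbf{cogenerated} by $\cC$ is $({}^\perp\cC,({}^\perp\cC)^\perp)$. A \textbf{filtration} of $X$ is a continuous increasing chain $\langle X_\alpha:\alpha\le\delta\rangle$ of submodules with $X_0=0$ and $X_\delta=X$. Its \textbf{layers} are the modules $X_{\alpha+1}/X_\alpha$. If each layer is isomorphic to a member of $\cS$, then $X$ is \textbf{$\cS$-filtered}, or a \textbf{transfinite extension} of members of $\cS$.

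\begin{fact}[{\cite[Lemma 1, Proposition 18, Theorem 2]{ET01}; \cite[Chapter 6]{GT}}]\label{fact_ET}
Let $\cC$ be a class and $\cS$ a set of $R$-modules.
\begin{enumerate}[label=(\alph*)]
\item\label{ET_Eklof} ${}^\perp\cC$ is closed under transfinite extensions.
\item\label{ET_Dual} Let $\langle K_\alpha:\alpha\le\delta\rangle$ be a continuous inverse system with $K_0=0$, in which each map $K_{\alpha+1}\to K_\alpha$ is onto and has kernel in $\cC^\perp$. Then $K_\delta\in\cC^\perp$.
\item\label{ET_Embed} Suppose $\nu\ge|R|+\aleph_0$, and $\cS$ consists of at most $\nu$ modules, each of size at most $\nu$. Then every module $U$ of size at most $2^\nu$ is a submodule of some $B\in\cS^\perp$ such that $|B|\le2^\nu$ and $B/U$ is $\cS$-filtered.
\item\label{ET_Summand} ${}^\perp(\cS^\perp)$ consists of the direct summands of $(\cS\cup\{R\})$-filtered modules.
\end{enumerate}
\end{fact}

For $\mu\ge|R|+\aleph_0$, call a class \textbf{${\le}\mu$-deconstructible} if it is the class of all $\cS$-filtered modules, for some set $\cS$ of modules of size at most $\mu$.

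\begin{fact}[{\v{S}\v{t}ov\'{\i}\v{c}ek \cite[Proposition 2.9]{Stovicek}, with Fact~\ref{fact_ET}\ref{ET_Summand}}]\label{fact_Decon}
The left class of a cotorsion pair generated by a set is ${\le}\mu$-deconstructible for some $\mu$. An intersection of at most $\mu$ many ${\le}\mu$-deconstructible classes is ${\le}\mu$-deconstructible.
\end{fact}

\begin{fact}[{Eklof--Trlifaj~\cite{ET00}, \v{S}aroch--Trlifaj~\cite{ST}; as formulated in \cite[Section 1]{Cox}}]\label{fact_Diamond}
Suppose $\Diamond_\lambda(S)$ holds for every stationary subset $S$ of every regular uncountable $\lambda$, as it does in $L$. If a cotorsion pair is cogenerated by a set and its left class is closed under elementary submodules, then it is generated by a set.
\end{fact}

Fix a countable field $k$. All tensor products are over $k$.

\begin{fact}\label{fact_Tensor}
Let $\Lambda$ and $\Gamma$ be $k$-algebras, $W$ a $\Lambda$-module, $K$ a $\Gamma$-module, and $B$ a $\Lambda\otimes\Gamma$-module. If $\Hom_\Lambda(W,B)=0$, then
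\[
\Ext^1_{\Lambda\otimes\Gamma}(W\otimes K,B)\ \simeq\ \Hom_\Gamma\big(K,\Ext^1_\Lambda(W,B)\big).
\]
\end{fact}
\begin{proof}
If $P_\bullet$ and $Q_\bullet$ are projective resolutions of $W$ and $K$, then $P_\bullet\otimes Q_\bullet$ is one of $W\otimes K$. The double complex $\Hom_\Gamma(Q_\bullet,\Hom_\Lambda(P_\bullet,B))$ gives a spectral sequence from $\Ext^p_\Gamma(K,\Ext^q_\Lambda(W,B))$ to $\Ext^{p+q}_{\Lambda\otimes\Gamma}(W\otimes K,B)$. Its row $q=0$ vanishes.
\end{proof}

A \textbf{graph} is a set with a binary relation. \textbf{WVP} says that there is no sequence of graphs $\langle X_\alpha:\alpha\in\Ord\rangle$ with exactly one homomorphism $X_\beta\to X_\alpha$ when $\alpha\le\beta$, and none when $\alpha>\beta$.

A cardinal $\kappa$ is \textbf{$\lambda$-strong} if there is an elementary $j:V\to M$, with $M$ transitive and critical point $\kappa$, such that $j(\kappa)>\lambda$ and $V_\lambda\subseteq M$. It is \textbf{$\cC$-strong}, for a class $\cC$, if for every $\lambda>\kappa$ there is such a $j$ that also satisfies $j(\cC\cap V_\kappa)\cap V_\lambda=\cC\cap V_\lambda$. \textbf{Ord is Woodin} means that each class $\cC$ has a $\cC$-strong cardinal. There is then a $\cC$-strong cardinal above any given $\gamma$, as one sees by passing to the class $(\cC\times\{0\})\cup\{(\gamma,1)\}$.

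\begin{theorem}[Wilson~\cite{Wilson}]\label{thm_Wilson}
WVP holds if and only if Ord is Woodin.\footnote{Wilson omits the clause $j(\kappa)>\lambda$, and notes that this does not change the notion of a $\cC$-strong cardinal.}
\end{theorem}

A regular uncountable cardinal $\kappa$ is \textbf{subtle} if, for every club $D\subseteq\kappa$ and every sequence $\langle a_\alpha:\alpha\in D\rangle$ with $a_\alpha\subseteq\alpha$, there are $\alpha<\beta$ in $D$ with $a_\alpha=a_\beta\cap\alpha$. \textbf{Ord is subtle} is the same assertion for club classes $D\subseteq\Ord$ and class sequences. A subtle $\kappa$ is inaccessible, so $V_\kappa$ satisfies ZFC and ``Ord is subtle''. If Ord is subtle, then this also holds in $L$, because classes of $L$ are classes of $V$.

\section{Proof of Theorem \ref{thm_Strong}}\label{sec_Strong}

Fix $R$, $\cC$, $Y$ and $\kappa$ as in the theorem. We build an inverse system of modules $Y_\alpha$, for $\alpha\le\kappa$, with maps $p_{\beta\alpha}:Y_\beta\to Y_\alpha$. Let $Y_0=Y$. For limit $\beta$, let $Y_\beta$ be the inverse limit, realized as the set of threads $\langle y_\alpha:\alpha<\beta\rangle$. Given $Y_\alpha$, choose a representing epimorphism $E\to Y_\alpha$ for each $C\in\cC\cap V_\alpha$ and each element of $\Ext^1(Y_\alpha,C)$. Let $Y_{\alpha+1}$ be the fibre product of all of these over $Y_\alpha$. Then $p_{\alpha+1,\alpha}$ is onto, its kernel is a product of members of $\cC$, and
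\begin{equation}\label{eq_Kill}
p_{\alpha+1,\alpha}\text{ factors through every extension of }Y_\alpha\text{ by a member of }\cC\cap V_\alpha.
\end{equation}
Since $\kappa$ is inaccessible, we can arrange that $Y_\alpha\in V_\kappa$ for all $\alpha<\kappa$. Then $Y_\kappa\subseteq V_{\kappa+1}$, so $|Y_\kappa|\le2^\kappa$.

All the maps $p_{\beta\alpha}$ are onto. Fact~\ref{fact_ET}\ref{ET_Dual}, applied to the modules $\ker p_{\alpha0}$, shows that $\ker p_{\kappa0}\in({}^\perp\cC)^\perp$. It remains to prove that $Y_\kappa\in{}^\perp\cC$. The following lemma adapts the way Wilson~\cite{Wilson} derives WVP from ``Ord is Woodin''. The additional point is that, for a continuous system, the homomorphism supplied by the embedding is a section.

\begin{lemma}\label{lem_Section}
Let $j:V\to M$ be elementary with critical point $\kappa$, and let $C\in j(\cC\cap V_\kappa)$. Then every exact sequence $0\to C\to E\xrightarrow{q}Y_\kappa\to0$ that belongs to $M$ splits in $V$.
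\end{lemma}
\begin{proof}
Let $\langle Y'_\alpha,p'_{\beta\alpha}:\alpha\le\beta\le j(\kappa)\rangle$ be the image of our system under $j$. Since $j$ fixes $V_\kappa$ pointwise, the two systems agree below $\kappa$. Since $V_{\kappa+1}\subseteq M$, they also agree at $\kappa$.

As $j$ fixes $R$ pointwise, $j\res Y_\kappa:Y_\kappa\to Y'_{j(\kappa)}$ is $R$-linear. For $y\in Y_\kappa$ and $\alpha<\kappa$,
\[
p'_{j(\kappa),\alpha}\big(j(y)\big)=j\big(p_{\kappa\alpha}(y)\big)=p_{\kappa\alpha}(y).
\]
So the threads $p'_{j(\kappa),\kappa}(j(y))$ and $y$ are equal. That is, $j\res Y_\kappa$ is a section of $p'_{j(\kappa),\kappa}$.

Choose $\alpha$ with $\kappa\le\alpha<j(\kappa)$ and $C\in V_\alpha$. In $M$, pull $q$ back along $p'_{\alpha\kappa}$. By \eqref{eq_Kill} and elementarity, $p'_{\alpha+1,\alpha}$ factors through this pullback. Hence $p'_{j(\kappa),\kappa}=q\circ h$ for some homomorphism $h$, and $h\circ(j\res Y_\kappa)$ is a section of $q$.
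\end{proof}

Now let $C\in\cC$, and let $0\to C\to E\to Y_\kappa\to0$ be exact. In case (a) of the theorem, take $\lambda>\kappa$ such that $V_\lambda$ contains this sequence, and let $j$ witness $\cC$-strongness for $\lambda$. In case (b), let $j$ witness $(\kappa+2)$-strongness, so that $C=j(C)\in j(\cC\cap V_\kappa)$. We may assume that the underlying set of $E$ is $C\times Y_\kappa$. Then the sequence is coded by a subset of $V_{\kappa+1}$, so it belongs to $M$. In both cases Lemma~\ref{lem_Section} shows that the sequence splits. This proves Theorem~\ref{thm_Strong}, and Corollary~\ref{cor_Cogen} follows from case (b).

\section{Proof of Theorem \ref{thm_NotGenerated}}\label{sec_NotGenerated}

\subsection{Separated modules}

For $\theta\in\{\omega,\omega_1\}$, let $\Lambda_\theta$ be the path algebra over $k$ of the quiver with two vertices $1,0$ and arrows $\sigma$ and $\pi_\xi$ ($\xi<\theta$), all from $1$ to $0$. A $\Lambda_\theta$-module is thus a vector space $X=X^1\oplus X^0$ with linear maps $\sigma,\pi_\xi:X^1\to X^0$.

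Call $X$ \textbf{separated} if each nonzero $x\in X^1$ has $\pi_\xi x\ne0$ for some $\xi$. Call it \textbf{strongly separated} if each nonzero $x\in X^1$ has $\pi_\xi x\neq0$ for all sufficiently large $\xi<\theta$. Both properties pass to submodules. They also pass to transfinite extensions, since a nonzero element has nonzero image in some layer.

Let $N_\theta$ be the module with $N_\theta^1=N_\theta^0=k$, $\sigma=1$, and all $\pi_\xi=0$. It has a projective resolution
\begin{equation}\label{eq_Resolution}
0\to P_0^{(\theta)}\to P_1\to N_\theta\to0,
\end{equation}
where $P_i$ is the projective at vertex $i$. So $\Hom(N_\theta,X)$ and $\Ext^1(N_\theta,X)$ are the kernel and cokernel of $(\pi_\xi)_{\xi<\theta}:X^1\to(X^0)^\theta$. In particular, $X$ is separated if and only if $\Hom(N_\theta,X)=0$.

The next lemma is a pigeonhole argument on a tree, of the kind familiar from Shelah's Black Box.

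\begin{lemma}\label{lem_BlackBox}
From a $\Lambda_\theta$-module $X$ and an infinite cardinal $\mu$ one can define a module $S\supseteq X$ such that $S/X$ is strongly separated, and $\Hom(S,B)=0$ for every separated $B$ of size at most $\mu$.
\end{lemma}
\begin{proof}
Let $I=\{(a,b):a<b<\mu^+\}$. Let $\Omega$ be the smallest set that contains $X^0$ and contains a new formal symbol $e(w,s,a)$ whenever $w\in\Omega$, $s\in I^{<\theta}$ and $a<\mu^+$. Obtain $S^0$ from $X^0$ by adjoining the new symbols as basis vectors. Obtain $S^1$ from $X^1$ by adjoining basis vectors $y(w,x)$ for $w\in\Omega$ and $x\in I^\theta$. Put
\[
\sigma y(w,x)=w,\qquad \pi_\xi y(w,x)=e(w,x\res\xi,a)-e(w,x\res\xi,b),\quad\text{where }x(\xi)=(a,b).
\]
Given finitely many distinct pairs $(w,x)$, the pairs $(w,x\res\xi)$ are distinct for all large $\xi$. The vectors $\pi_\xi y(w,x)$ are then linearly independent modulo $X^0$. So $S/X$ is strongly separated.

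Let $f:S\to B$, with $B$ separated and $|B|\le\mu$, and let $w\in\Omega$. By recursion on $\xi<\theta$, choose $x(\xi)=(a,b)$ so that $f$ takes the same value at $e(w,x\res\xi,a)$ and $e(w,x\res\xi,b)$. Every $\pi_\xi$ kills $f(y(w,x))$, so $f(y(w,x))=0$. Applying $\sigma$ gives $f(w)=0$. Hence $f$ vanishes on $S^0$, and then on $S^1$, because $B$ is separated.
\end{proof}

\subsection{Good modules}

Put $\Lambda=\Lambda_\omega$, $\Lambda'=\Lambda_{\omega_1}$, $N=N_\omega$, $N'=N_{\omega_1}$, and
\[
R_1=\Lambda\otimes\Lambda'.
\]
This ring has cardinality $\aleph_1$ and global dimension $2$.\footnote{Each factor has projective dimension at most $1$ as a bimodule over itself, so $R_1$ has global dimension at most $2$. By \eqref{eq_Resolution}, $\Ext^2(N\otimes N',P_0\otimes P_0)\ne0$.} An $R_1$-module has the form $B=\bigoplus_{i,j<2}B^{ij}$. We write $\pi_n:B^{1j}\to B^{0j}$ for the arrows $\pi$ of $\Lambda$, and $\pi'_\xi:B^{i1}\to B^{i0}$ for those of $\Lambda'$. Call $B$ \textbf{good} if:
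\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} $B$ is separated over $\Lambda$;
\item\label{G2} $B$ is strongly separated over $\Lambda'$; and
\item\label{G3} $\Ext^1_{R_1}(N\otimes N',B)=0$.
\end{enumerate}
Tensoring the two resolutions \eqref{eq_Resolution} shows that \ref{G3} has the following meaning. Whenever $u_n\in B^{01}$ and $v_\xi\in B^{10}$ satisfy
\begin{equation}\label{eq_Compatible}
\pi'_\xi u_n=\pi_nv_\xi\quad\text{for all }n<\omega\text{ and }\xi<\omega_1,
\end{equation}
there is a $z\in B^{11}$ with $\pi_nz=u_n$ and $\pi'_\xi z=v_\xi$ for all $n$ and $\xi$. The next lemma is the reason for using two different values of $\theta$.

\begin{lemma}\label{lem_Good}
\begin{enumerate}[label=(\roman*)]
\item If $X$ is a separated $\Lambda$-module and $X'$ is a strongly separated $\Lambda'$-module, then $X\otimes X'$ is good.
\item Transfinite extensions of good modules, and in particular direct sums of them, are good.
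\end{enumerate}
\end{lemma}
\begin{proof}
In both parts \ref{G1} and \ref{G2} are clear. Let $u_n$ and $v_\xi$ satisfy \eqref{eq_Compatible}.

(i) Choose a countable subspace $U\subseteq X'^1$ with all $u_n\in X^0\otimes U$. By strong separation, some $\pi'_\xi$ is injective on $U$. Let $\rho:X'^0\to U$ be a linear map such that $\rho\pi'_\xi$ is the identity on $U$, and put $z=(1\otimes\rho)v_\xi$. Then
\[
\pi_nz=(1\otimes\rho)\pi_nv_\xi=(1\otimes\rho)\pi'_\xi u_n=u_n.
\]
For each $\eta<\omega_1$ it follows that $\pi_n(\pi'_\eta z-v_\eta)=\pi'_\eta u_n-\pi_nv_\eta=0$ for all $n$. So $\pi'_\eta z=v_\eta$ by \ref{G1}.

(ii) We use induction on the length of a filtration $\langle B_\alpha:\alpha\le\delta\rangle$ of $B$ with good layers. The successor step follows from the long exact sequence for $\Ext$. Let $\delta$ be a limit, and note that each $B/B_\alpha$ satisfies \ref{G1} and \ref{G2}.

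We first find $\alpha<\delta$ such that $B_\alpha$ contains every $u_n$. This is immediate if $\cf\delta>\omega$. If $\cf\delta=\omega$, choose $\alpha$ such that $v_\xi\in B_\alpha$ for uncountably many $\xi$. For those $\xi$ we have $\pi'_\xi u_n=\pi_nv_\xi\in B_\alpha$. So $u_n\in B_\alpha$, by \ref{G2} for $B/B_\alpha$.

Now $\pi_nv_\xi=\pi'_\xi u_n\in B_\alpha$ for all $n$ and $\xi$. So every $v_\xi$ lies in $B_\alpha$, by \ref{G1} for $B/B_\alpha$. The induction hypothesis provides $z$ inside $B_\alpha$.
\end{proof}

We now combine two instances of Lemma~\ref{lem_BlackBox}, the second much larger than the first. Black boxes of rapidly increasing sizes are combined, for a different purpose, in Shelah~\cite{Shelah}.

\begin{lemma}\label{lem_Vanish}
Let $\mu=\mu^{\aleph_1}$ be infinite. Let $S$ be a $\Lambda$-module with no nonzero map to a separated module of size at most $\mu$. Let $S'$ be a $\Lambda'$-module with no nonzero map to a separated module of size at most $2^{|S|+\mu}$. Then $\Ext^1_{R_1}(S\otimes S',B)=0$ for every good $B$ of size at most $\mu$.
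\end{lemma}
\begin{proof}
Consider the $\Lambda$-module $W=\Ext^1_{\Lambda'}(N',B)$ and the $\Lambda'$-module $W'=\Ext^1_\Lambda(S,B)$. We have $|W|\le\mu^{\aleph_1}=\mu$ and $|W'|\le2^{|S|+\mu}$. Since $\Hom_{\Lambda'}(N',B)=0=\Hom_\Lambda(S,B)$, Fact~\ref{fact_Tensor} gives
\[
\Ext^1_{R_1}(X\otimes N',B)\simeq\Hom_\Lambda(X,W),\qquad
\Ext^1_{R_1}(S\otimes X',B)\simeq\Hom_{\Lambda'}(X',W')
\]
for all $X$ and $X'$. Taking $X=N$, condition \ref{G3} says that $W$ is separated. Taking $X=S$, we get $\Ext^1_{R_1}(S\otimes N',B)=0$. Taking $X'=N'$, this says that $W'$ is separated. Taking $X'=S'$ finishes the proof.
\end{proof}

\subsection{A chain of good modules}\label{subsec_Chain}

We define continuous increasing chains of $\Lambda$-modules $S_\alpha$ and $\Lambda'$-modules $S'_\alpha$, for $\alpha\in\Ord$, and put
\[
Z_\alpha=S_\alpha\otimes S'_\alpha.
\]
The construction depends on a nondecreasing sequence of cardinals $\nu_\alpha\ge\aleph_1$, where $\nu_\alpha$ may be chosen after $Z_\alpha$ is known. Write $\mu_\alpha=2^{\nu_\alpha}$.

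Let $S_0$ and $S'_0$ be one-dimensional and concentrated at the vertex $0$. Obtain $S_{\alpha+1}$ by applying Lemma~\ref{lem_BlackBox} to $S_\alpha$ and $\mu_\alpha$. Obtain $S'_{\alpha+1}$ by applying it to $S'_\alpha$ and $2^{|S_{\alpha+1}|+\mu_\alpha}$. All of these modules are strongly separated.

\begin{lemma}\label{lem_Chain}
\begin{enumerate}[label=(\roman*)]
\item\label{Z_Good} All $Z_\alpha$ and all $Z_{\alpha+1}/Z_\alpha$ are good.
\item\label{Z_Hom} If $B$ satisfies \ref{G1} and $|B|\le\mu_\beta$, then $\Hom_{R_1}(Z_\alpha,B)=0$ for all $\alpha>\beta$.
\item\label{Z_Ext} If $B$ is good and $|B|\le\mu_\beta$, then $\Ext^1_{R_1}(Z_{\alpha+1},B)=0$ for all $\alpha\ge\beta$, and $\Ext^1_{R_1}(Z_{\alpha+1}/Z_\alpha,B)=0$ for all $\alpha>\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The module $Z_{\alpha+1}/Z_\alpha$ has a filtration with the two layers $S_\alpha\otimes(S'_{\alpha+1}/S'_\alpha)$ and $(S_{\alpha+1}/S_\alpha)\otimes S'_{\alpha+1}$. So (i) follows from Lemma~\ref{lem_Good}. Over $\Lambda$, the module $Z_\alpha$ is a direct sum of copies of $S_\alpha=\bigcup_{\beta\le\xi<\alpha}S_{\xi+1}$, which gives (ii). The first half of (iii) is Lemma~\ref{lem_Vanish}. The second half follows from the exact sequence
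\[
\Hom(Z_\alpha,B)\to\Ext^1(Z_{\alpha+1}/Z_\alpha,B)\to\Ext^1(Z_{\alpha+1},B).\qedhere
\]
\end{proof}

To prove Theorem~\ref{thm_NotGenerated}, take $\nu_\alpha=|Z_\alpha|+|\alpha|+\aleph_1$, and let $(\cA,\cB)$ be the cotorsion pair of $R_1$-modules generated by $\{Z_{\alpha+1}:\alpha\in\Ord\}$. Given $\mu$, choose $\beta$ with $\mu\le\mu_\beta$. We show that $A=Z_{\beta+1}$ is as required.

Let $U\subseteq Z_{\beta+1}$ be nonzero of size at most $\mu$. Then $U\subseteq X\otimes X'$ for some submodules $X\subseteq S_{\beta+1}$ and $X'\subseteq S'_{\beta+1}$ of size at most $\mu_\beta$. Apply Fact~\ref{fact_ET}\ref{ET_Embed} to $X\otimes X'$ and $\cS=\{Z_{\alpha+1}:\alpha<\beta\}$. The resulting module $B\in\cS^\perp$ has size at most $\mu_\beta$, and is good by Lemma~\ref{lem_Good}. So $B\in\cB$ by Lemma~\ref{lem_Chain}\ref{Z_Ext}. By Lemma~\ref{lem_Chain}\ref{Z_Hom}, the inclusion $U\to B$ does not extend to $Z_{\beta+1}$. Hence $\Ext^1(Z_{\beta+1}/U,B)\ne0$, and $Z_{\beta+1}/U\notin\cA$.

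If $\cA$ were ${\le}\mu$-deconstructible, the first nonzero term of a filtration of $Z_{\beta+1}$ would contradict this. So by Fact~\ref{fact_Decon}, the pair is not generated by a set.

\section{Proof of Theorem \ref{thm_Main}}\label{sec_Main}

Assume WVP, and let $(\cA,\cB)$ be a cotorsion pair. By Theorem~\ref{thm_Wilson} there are arbitrarily large $\cB$-strong cardinals, so the pair is complete by Theorem~\ref{thm_Strong}. Thus \eqref{main_WVP} implies \eqref{main_Complete}. Each class ${}^\perp\cC$ is the left class of a cotorsion pair, so \eqref{main_Complete} implies \eqref{main_Precover}. The rest of this section proves that \eqref{main_Precover} fails when WVP does.

\subsection{From graphs to modules}

Let $\cG$ be the category of graphs whose vertex sets are subsets of $\omega$. Let $\Gamma$ be the free $k$-algebra on a variable $t$ and variables $\hat u$, one for each morphism $u$ of $\cG$. The ring in Theorem~\ref{thm_Main} is
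\[
R_2=R_1\otimes\Gamma.
\]
For a graph $X$, let $F(X)$ be the vector space whose basis consists of all homomorphisms $x:C\to X$ with $C\in\cG$. Let $t$ act as $0$. Let $\hat ux=x\circ u$ if the codomain of $u$ is the domain of $x$, and $\hat ux=0$ otherwise. Then $F$ is a functor from graphs to $\Gamma$-modules.

For $C\in\cG$, let $1_C$ be the identity, and let $\iota_{C,n}$ be the inclusion into $C$ of the induced subgraph on $C\cap n$. Call a $\Gamma$-module $M$ \textbf{finitely determined} if, for all $C\in\cG$ and $m\in M$,
\[
\big(\hat1_Cm=m\ \text{ and }\ \hat\iota_{C,n}m=0\text{ for all }n\big)\implies m=0.
\]
This property passes to submodules and transfinite extensions. Each $F(X)$ has it, because finitely many distinct maps on $C$ have distinct restrictions to some $C\cap n$.

Part (i) of the next lemma follows an idea of Prze\'zdziecki~\cite{Prz}, and part (ii) is in the spirit of Chase's Lemma~\cite{Chase}.

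\begin{lemma}\label{lem_Graphs}
Let $X$ be a graph and let $f:F(X)\to M$ be a nonzero map of $\Gamma$-modules.
\begin{enumerate}[label=(\roman*)]
\item\label{Gr_Hom} If $M=F(X')$, then there is a graph homomorphism $X\to X'$.
\item\label{Gr_Layer} If $\langle M_i:i\le\delta\rangle$ is a filtration of $M$ with finitely determined layers, then $F(X)$ has a nonzero map to some layer.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a$ and $b$ range over countable subsets of $X$, viewed as induced subgraphs. For each $a$, fix an isomorphism $x_a$ from some $C_a\in\cG$ onto $a$, and regard $x_a$ as a basis element of $F(X)$. Every basis element with range inside $a$ has the form $\hat ux_a$. In particular, the $x_a$ generate $F(X)$.

(i) Since $\hat1_{C_a}$ fixes $f(x_a)$, this element is a linear combination of homomorphisms $C_a\to X'$. Transport it along $x_a$ to a linear combination $\phi_a$ of homomorphisms $a\to X'$. If $a\subseteq b$, then $\phi_b$ restricts to $\phi_a$, so the support of $\phi_b$ is at least as large as that of $\phi_a$. Countable sets are closed under countable unions, so these finite sizes have a maximum, attained at some $a_0$. It is positive because $f\ne0$. For $a_0\subseteq a\subseteq b$, restriction is therefore a bijection from the support of $\phi_b$ onto that of $\phi_a$. A fixed map in the support of $\phi_{a_0}$ thus has coherent extensions to all $b\supseteq a_0$. Their union is a homomorphism $X\to X'$.

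(ii) Let $\rho(a)$ be the least $i$ with $f(x_a)\in M_i$. Then $\rho$ is monotone, and its values are never limit ordinals. We claim that $\rho(a)=\rho(s)$ for some finite $s\subseteq a$. Let $i$ be the supremum of $\rho(s)$ over finite $s\subseteq a$. Then $\hat\iota_{C_a,n}f(x_a)\in M_i$ for all $n$. As $M/M_i$ is finitely determined, $f(x_a)\in M_i$. So $\rho(a)=i$, and the supremum is attained because it is not a limit ordinal.

If $\rho$ had no maximum, there would be a chain $a_0\subseteq a_1\subseteq\cdots$ along which $\rho$ strictly increases, and its union would violate the claim. So $\rho$ has a maximum. Since $f\neq0$, it has the form $i+1$. The image of $f$ is contained in $M_{i+1}$ but not in $M_i$.
\end{proof}

\subsection{The cotorsion pair}

Let $\langle X_\alpha:\alpha\in\Ord\rangle$ be a counterexample to WVP, and put $G_\alpha=F(X_\alpha)$. The unique homomorphisms $X_\beta\to X_\alpha$ induce an inverse system of maps $p_{\beta\alpha}:G_\beta\to G_\alpha$, for $\alpha\le\beta$. These maps are nonzero, because they send basis elements to basis elements.

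Let $G_\gamma[t]=G_\gamma\otimes k[t]$, where the $\hat u$ act on the first factor and $t$ acts by multiplication on the second. This is a finitely determined $\Gamma$-module, and evaluation at $0$ is a surjective $\Gamma$-linear map $G_\gamma[t]\to G_\gamma$. For all $\beta$ and $\gamma$,
\begin{equation}\label{eq_NoMaps}
\Hom_\Gamma(G_\beta,G_{\beta+1})=0\quad\text{and}\quad\Hom_\Gamma(G_\beta,G_\gamma[t])=0.
\end{equation}
The first equation is Lemma~\ref{lem_Graphs}\ref{Gr_Hom}. The second holds because $t$ kills $G_\beta$ and acts injectively on $G_\gamma[t]$.

Build the chain $\langle Z_\alpha\rangle$ of Section~\ref{subsec_Chain}, this time with
\[
\nu_\beta=|Z_\beta|+2^{\aleph_0}+\sum_{\gamma\le\beta}2^{|G_\gamma|}.
\]
Suppose $G$ is a $\Gamma$-module equipped with a map $q:G\to G_\gamma$. The submodules $K_\alpha=\ker(p_{\gamma\alpha}q)$, for $\alpha\le\gamma$, form a decreasing chain. Define an $R_2$-module
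\[
\widetilde G=Z_0\otimes G+\sum_{\alpha\le\gamma}Z_{\alpha+1}\otimes K_\alpha\ \subseteq\ Z_{\gamma+1}\otimes G.
\]
A submodule $H\subseteq G_\beta$ will always be equipped with its inclusion. In that case $K_\beta=0$, so $\widetilde H\subseteq Z_\beta\otimes G_\beta$. We call an $R_2$-module good if it is good over $R_1$.

\begin{lemma}\label{lem_Tilde}
The module $\widetilde G$ is good. If $\beta\le\gamma$ and $H\subseteq G_\beta$ is the image of $p_{\gamma\beta}q$, then $1\otimes p_{\gamma\beta}q$ maps $\widetilde G$ onto $\widetilde H$. The kernel of this surjection has a filtration with layers
\[
Z_{\beta+1}\otimes K_\beta\quad\text{and}\quad(Z_{\alpha+1}/Z_\alpha)\otimes K_\alpha\quad(\beta<\alpha\le\gamma).
\]
\end{lemma}
\begin{proof}
For $\alpha\le\gamma$, choose vector space complements $Z_{\alpha+1}=Z_\alpha\oplus D_\alpha$. The chain of the $Z_\alpha$ is continuous and the $K_\alpha$ decrease, so as a vector space
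\[
\widetilde G=(Z_0\otimes G)\oplus\bigoplus_{\alpha\le\gamma}(D_\alpha\otimes K_\alpha).
\]
Intersecting $\widetilde G$ with the submodules $Z_\alpha\otimes G$ therefore gives a filtration with layers $Z_0\otimes G$ and $(Z_{\alpha+1}/Z_\alpha)\otimes K_\alpha$. Over $R_1$ these are direct sums of good modules, by Lemma~\ref{lem_Chain}\ref{Z_Good}. So $\widetilde G$ is good.

The map $1\otimes p_{\gamma\beta}q$ respects the displayed decomposition. It sends $Z_0\otimes G$ onto $Z_0\otimes H$. It sends $D_\alpha\otimes K_\alpha$ onto $D_\alpha\otimes(H\cap\ker p_{\beta\alpha})$ if $\alpha\le\beta$, and to zero if $\alpha>\beta$. Hence its image is $\widetilde H$, and its kernel is
\[
(Z_{\beta+1}\otimes K_\beta)\oplus\bigoplus_{\beta<\alpha\le\gamma}(D_\alpha\otimes K_\alpha).
\]
Intersect this with the submodules $Z_\alpha\otimes G$ for $\alpha>\beta$.
\end{proof}

Equip $G_\gamma[t]$ with evaluation at $0$, and put
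\[
A_\gamma=\widetilde{G_\gamma[t]}.
\]
Let $(\cA,\cB)$ be the cotorsion pair of $R_2$-modules generated by $\{A_\gamma:\gamma\in\Ord\}$. For small good modules, membership in $\cB$ can be secured by a set of conditions. Let
\[
\cS_\beta=\{A_\gamma:\gamma<\beta\}\cup\{\widetilde H:H\text{ is a submodule of }G_\beta\}.
\]
This set consists of at most $\nu_\beta$ good modules, each of size at most $\nu_\beta$.

\begin{lemma}\label{lem_InB}
If $B\in\cS_\beta^\perp$ is good and $|B|\le\mu_\beta$, then $B\in\cB$.
\end{lemma}
\begin{proof}
We must show that $\Ext^1_{R_2}(A_\gamma,B)=0$ for $\gamma\ge\beta$. By Lemma~\ref{lem_Tilde}, $A_\gamma$ has a filtration whose top layer lies in $\cS_\beta$. Its other layers have the form $W\otimes K$, where $W$ is $Z_{\beta+1}$ or is $Z_{\alpha+1}/Z_\alpha$ for some $\alpha>\beta$. By Lemma~\ref{lem_Chain}, $\Hom_{R_1}(W,B)=\Ext^1_{R_1}(W,B)=0$. So $\Ext^1_{R_2}(W\otimes K,B)=0$ by Fact~\ref{fact_Tensor}. Now apply Fact~\ref{fact_ET}\ref{ET_Eklof}.
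\end{proof}

\subsection{A module without a precover}

Let $Y=\widetilde{G_0}=Z_0\otimes G_0$. For each $\beta$, Lemma~\ref{lem_Tilde} provides maps
\[
A_\beta\xrightarrow{\ r_\beta\ }\widetilde{G_\beta}\xrightarrow{\ s_\beta\ }Y.
\]
Here $r_\beta$ is onto with kernel $Z_{\beta+1}\otimes tG_\beta[t]$, and $s_\beta$ is induced by $1\otimes p_{\beta0}$. Suppose, for a contradiction, that $g:A\to Y$ is an $\cA$-precover. Fix $\beta$ with $|A|\le\mu_\beta$.

The module $U=\ker r_0$ is good and has size at most $\mu_{\beta+1}$. By Fact~\ref{fact_ET}\ref{ET_Embed}, it is contained in some $B\in\cS_{\beta+1}^\perp$ of size at most $\mu_{\beta+1}$, with $B/U$ filtered by $\cS_{\beta+1}$. Then $B$ is good, so $B\in\cB$ by Lemma~\ref{lem_InB}. Push out $0\to U\to A_0\to Y\to0$ along $U\subseteq B$ to get
\[
0\longrightarrow B\longrightarrow E\xrightarrow{\ e\ }Y\longrightarrow0.
\]
Since $A_0\subseteq E$ and $E/A_0\simeq B/U$, the module $E$ is $\cS_{\beta+1}$-filtered. In particular it is good.

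The map $s_\beta r_\beta$ factors through $g$, because $g$ is a precover. The map $g$ factors through $e$, because $\Ext^1(A,B)=0$. So there is an $f:A_\beta\to E$ that factors through $A$ and satisfies $ef=s_\beta r_\beta$. The image of $f$ satisfies \ref{G1} and has size at most $\mu_\beta$. Over $R_1$, the kernel of $r_\beta$ is a direct sum of copies of $Z_{\beta+1}$. So $f$ vanishes on that kernel, by Lemma~\ref{lem_Chain}\ref{Z_Hom}. We obtain a map
\[
\bar f:\widetilde{G_\beta}\to E\quad\text{with}\quad e\bar f=s_\beta.
\]
Restrict $\bar f$ to $Z_0\otimes G_\beta$, which is isomorphic to $G_\beta$ over $\Gamma$. Since $p_{\beta0}\ne0$, this gives a nonzero $\Gamma$-linear map $G_\beta\to E$.

Over $\Gamma$, each member of $\cS_{\beta+1}$ embeds in a direct sum of copies of $G_{\beta+1}$, or of copies of some $G_\gamma[t]$. It is therefore finitely determined, and by \eqref{eq_NoMaps} it receives no nonzero map from $G_\beta$. As $E$ is $\cS_{\beta+1}$-filtered, this contradicts Lemma~\ref{lem_Graphs}\ref{Gr_Layer}. So $\cA={}^\perp\cB$ is not precovering, and Theorem~\ref{thm_Main} is proved.

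\section{Proof of Theorem \ref{thm_Subtle}}\label{sec_Subtle}

For abelian groups, every class ${}^\perp\cC$ is closed under subgroups. Since pairs generated by a set are complete \cite{ET01}, statement \eqref{sub_Cox} of the theorem implies both \eqref{sub_Salce} and \eqref{sub_Cogen}. We show that \eqref{sub_Subtle} implies that \eqref{sub_Cox} holds in $L$, and then that each of \eqref{sub_Salce} and \eqref{sub_Cogen} yields a model of \eqref{sub_Subtle}.

\subsection{The upper bound}

Assume that $V=L$ and Ord is subtle. Let $\cC$ be a class of $R$-modules as in \eqref{sub_Cox}. Put $\cA={}^\perp\cC$ and $\cA_\nu={}^\perp(\cC\cap V_\nu)$. The classes $\cA_\nu$ decrease continuously, have intersection $\cA$, and are closed under elementary submodules. By Fact~\ref{fact_Diamond}, it suffices to show that $\cA=\cA_\nu$ for some $\nu$. Suppose not.

By Facts~\ref{fact_Diamond} and~\ref{fact_Decon}, each $\cA_\nu$ is ${\le}\mu$-deconstructible for all large $\mu$. Also, there is only a set of isomorphism types of each size. So there is a club class $D$ of cardinals $\mu>|R|+\aleph_0$ such that:
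\begin{enumerate}[label=(\roman*)]
\item $\cA_\nu$ is ${\le}\mu$-deconstructible for all $\nu<\mu$; and
\item every member of $\cA_\mu$ of size less than $\mu$ belongs to $\cA$.
\end{enumerate}
Let $\mu\in D$. By (i) and Fact~\ref{fact_Decon}, the class $\cA_\mu=\bigcap_{\nu<\mu}\cA_\nu$ is ${\le}\mu$-deconstructible. Since $\cA_\mu\ne\cA$ and $\cA$ is closed under transfinite extensions, some module in $\cA_\mu\setminus\cA$ has size at most $\mu$. By (ii) its size is exactly $\mu$. Let $X_\mu$ be the $<_L$-least such module with underlying set $\mu$.

Enumerate the formulas in the language of $R$-modules as $\varphi_i$, for $i<|R|+\aleph_0$. Fix a G\"odel coding of finite sequences of ordinals under which all infinite cardinals are closed. Let $a_\mu\subseteq\mu$ be the set of codes of the tuples $(i,\xi_1,\dots,\xi_n)$ with $X_\mu\models\varphi_i(\xi_1,\dots,\xi_n)$. Subtlety gives $\mu<\mu'$ in $D$ with $a_\mu=a_{\mu'}\cap\mu$. Then $X_\mu$ is an elementary submodule of $X_{\mu'}$, so $X_\mu\in\cA_{\mu'}$. By (ii) for $\mu'$ we get $X_\mu\in\cA$, a contradiction.

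\subsection{A tree of rigid groups}

If $L$ has a subtle cardinal $\kappa$, then $L_\kappa$ is a model of \eqref{sub_Subtle}. So the lower bound follows from:

\begin{theorem}\label{thm_Ab}
Suppose that, in $L$, there is no subtle cardinal and Ord is not subtle. Then there is a class $\cC$ of abelian groups such that $\bQ$ has no ${}^\perp\cC$-precover, and ${}^\perp\cC\neq{}^\perp\cC_0$ for every set $\cC_0\subseteq\cC$.
\end{theorem}

In this subsection we work inside $L$. By Lemma~\ref{lem_Antichain} there are sequences
\[
x_\mu:\mu\to\{1,2,3,4\}\qquad(1\le\mu\in\Ord),
\]
none of which is an initial segment of another. Let $T_\mu$ be the set of all $t:\mu\to\{0,\dots,4\}$ that have no $x_\nu$ as a proper initial segment. So $x_\mu\in T_\mu$. Call the other members of $T_\mu$ \textbf{live}; this includes the empty sequence. The members of $T_{\mu+1}$ are the sequences $t^\frown i$ with $t\in T_\mu$ live and $i<5$. A live sequence stays live when extended by any number of zeros.

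Split the primes into two infinite sets $\Pi_0$ and $\Pi_1$. Let $P$ and $Q$ be the subgroups of $\bQ$ generated by $\{1/p:p\in\Pi_0\}$ and $\{1/p:p\in\Pi_1\}$, respectively. Then $\End P=\End Q=\bZ$ and $\Hom(P,Q)=\Hom(Q,P)=0$. The group $\Ext^1(Q,P)$ is the quotient of $\prod_{p\in\Pi_1}\bZ/p$ by a countable subgroup, so it has uncountable rank. (Rank always means torsion-free rank.)

By recursion on $\mu$ we define groups $M_t$ for $t\in T_\mu$, in a manner reminiscent of the classical transfinite constructions of rigid systems (see \cite{Fuchs}). We write
\[
C_0=Q\qquad\text{and}\qquad C_\mu=M_{x_\mu}\quad(\mu\ge1).
\]
For each live $t\in T_\mu$ and each $i<5$, we will choose an extension
\[
0\to P\to E_{t^\frown i}\to C_\mu\to0.
\]
For $t\in T_\mu$, the group $M_t$ is the amalgamated sum over $P$ of the groups $E_{t\res(\nu+1)}$, for $\nu<\mu$. Thus $M_\emptyset=P$, the groups $M_{t\res\nu}$ form a continuous chain, and
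\begin{equation}\label{eq_Quotient}
M_t/M_{t\res\nu}\ \simeq\bigoplus_{\nu\le\xi<\mu}C_\xi.
\end{equation}
By induction, $M_t$ is torsion-free of size at most $|\mu|+\aleph_0$. The only requirement on our choices is:
\begin{equation}\label{eq_Independent}
\text{the classes }e_{t,i}\in\Ext^1(C_\mu,M_t)\text{ of the groups }M_{t^\frown i}\ (i<5)\text{ are linearly independent over }\bZ.
\end{equation}
Since $e_{t,i}$ is the image of the class of $E_{t^\frown i}$, part \ref{T_Rank} of the next lemma shows that this can always be achieved.

\begin{lemma}\label{lem_Tree}
Suppose \eqref{eq_Independent} holds at all levels below $\mu$, and let $s,t\in T_\mu$.
\begin{enumerate}[label=(\alph*)]
\item\label{T_Hom} $\Hom(C_\nu,M_t)=0$ for all $\nu<\mu$.
\item\label{T_Rigid} $\End M_t=\bZ$, and $\Hom(M_s,M_t)=0$ if $s\ne t$.
\item\label{T_Rank} If $t$ is live, the image of $\Ext^1(C_\mu,P)\to\Ext^1(C_\mu,M_t)$ has uncountable rank.
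\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $\mu$. The case $\mu=0$ was noted above, so let $\mu\ge1$. For $\nu<\mu$, the induction hypothesis and the choice of $P$ and $Q$ give the following:
\begin{itemize}
\item $\End C_\nu=\bZ$, and $\Hom(C_\nu,C_\xi)=0$ for $\nu<\xi<\mu$;
\item $\Hom(C_\nu,M_r)=\Hom(M_r,C_\nu)=0$ for all live $r\in T_\nu$.
\end{itemize}

(a) By \eqref{eq_Quotient}, $\Hom(C_\nu,M_t/M_{t\res\nu})=\bZ$. So there is an exact sequence
\begin{equation}\label{eq_LES}
0\to\Hom(C_\nu,M_t)\to\bZ\to\Ext^1(C_\nu,M_{t\res\nu})\to\Ext^1(C_\nu,M_t),
\end{equation}
in which $1$ is sent to $e_{t\res\nu,t(\nu)}$. This element has infinite order, so $\Hom(C_\nu,M_t)=0$.

(b) Let $f:M_s\to M_t$. Suppose first that $\mu=\nu+1$, and write $s={s'}^\frown i$ and $t={t'}^\frown j$. Since $\Hom(M_{s'},C_\nu)=0$, the map $f$ restricts to some $f':M_{s'}\to M_{t'}$. By (a), $f$ is determined by $f'$. If $s'\ne t'$, then $f'=0$. Otherwise $f'$ is multiplication by an integer $n$, which settles the case $s=t$. If $s'=t'$ and $i\ne j$, then $f$ induces multiplication by some integer $m$ on $C_\nu$, and $ne_{t',i}=me_{t',j}$. So $n=0$.

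Now suppose $\mu$ is a limit. Since $P$ has rank one and the groups \eqref{eq_Quotient} are torsion-free, $f(P)\subseteq M_{t\res\nu}$ for all large $\nu<\mu$. For such $\nu$, the induced map $M_{s\res\nu}/P\to M_t/M_{t\res\nu}$ goes from $\bigoplus_{\xi<\nu}C_\xi$ to $\bigoplus_{\nu\le\xi<\mu}C_\xi$, so it is zero. Thus $f$ maps $M_{s\res\nu}$ into $M_{t\res\nu}$ for all large $\nu$, and the induction hypothesis applies.

(c) For $\nu<\mu$, let $I_\nu$ be the image of $\Ext^1(C_\nu,P)$ in $\Ext^1(C_\nu,M_t)$. The last map in \eqref{eq_LES} has cyclic kernel, so $I_\nu$ has uncountable rank by the induction hypothesis. Hence $\prod_{\nu<\mu}I_\nu$ has rank greater than $|\mu|+\aleph_0$; for infinite $\mu$, this is because it contains a copy of $\bZ^\mu$. Since $C_\mu/P\simeq\bigoplus_{\nu<\mu}C_\nu$, there is an exact sequence
\[
\Hom(P,M_t)\to\prod_{\nu<\mu}\Ext^1(C_\nu,M_t)\to\Ext^1(C_\mu,M_t).
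\]
Its first term has size at most $|\mu|+\aleph_0$. So the image of $\prod_\nu I_\nu$ in $\Ext^1(C_\mu,M_t)$ has uncountable rank. By naturality, it lies inside the image of $\Ext^1(C_\mu,P)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_Ab}}

We return to $V$, keeping the sets $T_\mu$ and the groups constructed in $L$. Let $\cF_\mu$ be the class of torsion-free groups $A$ such that $\Hom(C_\nu,A)=0$ for all $\nu<\mu$. Each $M_t$ and each $C_\mu$ has a distinguished element $1$, coming from $P$ or $Q$. By \eqref{eq_Quotient},
\begin{equation}\label{eq_Determined}
\text{if }A\in\cF_\mu\text{ and }t\in T_\mu,\text{ then maps }M_t\to A\text{ and }C_\mu\to A\text{ are determined by their values at }1.
\end{equation}

\begin{lemma}\label{lem_Transfinite}
Each $\cF_\mu$ is closed under subgroups and transfinite extensions.
\end{lemma}
\begin{proof}
Closure under subgroups is clear. For transfinite extensions we use induction on $\mu$, where only the successor step $\mu=\nu+1$ needs proof. Let $\langle A_i\rangle$ be a filtration of $A$ with layers in $\cF_{\nu+1}$. By induction, each $A/A_i$ lies in $\cF_\nu$. Suppose $f:C_\nu\to A$ is nonzero. By \eqref{eq_Determined}, $f(1)\ne0$, so $f(1)\in A_{i+1}\setminus A_i$ for some $i$. By \eqref{eq_Determined} for $A/A_{i+1}$, the image of $f$ lies in $A_{i+1}$. So $f$ induces a nonzero map $C_\nu\to A_{i+1}/A_i$, a contradiction.
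\end{proof}

The next lemma transfers Lemma~\ref{lem_Tree}\ref{T_Hom} from $L$ to $V$.

\begin{lemma}\label{lem_Absolute}
For every $\mu$:
\begin{enumerate}[label=(\roman*)]
\item $M_t\in\cF_\mu$ whenever $t\in T_\lambda$ and $\lambda\ge\mu$;
\item if $A\in\cF_\mu\cap L$, then every homomorphism $f:C_\mu\to A$ belongs to $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove both parts by induction on $\mu$. Part (i) is trivial at $0$ and at limits. At $\mu=\nu+1$, the induction hypothesis shows that every map $C_\nu\to M_t$ lies in $L$. It is therefore zero, by Lemma~\ref{lem_Tree}\ref{T_Hom}.

For (ii), note that a map from a subgroup of $\bQ$ containing $1$ to a torsion-free group is definable from its value at $1$. This settles $\mu=0$, and shows that $f\res P\in L$ when $\mu\ge1$. Let $\nu<\mu$ and $E=E_{x_\mu\res(\nu+1)}$. In $L$, push out $E$ along $f\res P$ to get an exact sequence $0\to A\to A'\to C_\nu\to0$. Both $A$ and $C_\nu$ lie in $\cF_\nu$, so $A'$ does too. The map $f\res E$ corresponds to a splitting $C_\nu\to A'$, which lies in $L$ by induction. So $f\res E\in L$. Moreover $f\res E$ is the only extension of $f\res P$ to $E$, because $\Hom(C_\nu,A)=0$. The groups $E$ generate $C_\mu$, so $f$ can be defined in $L$ from $f\res P$.
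\end{proof}

For $\mu\ge1$, let $(\cA_\mu,\cB_\mu)$ be the cotorsion pair generated by $\{M_t:t\in T_\mu\}$. Put
\[
\cC=\bigcup_{\mu\ge1}\cB_\mu\qquad\text{and}\qquad\cA={}^\perp\cC=\bigcap_{\mu\ge1}\cA_\mu.
\]
The generators of $\cA_\mu$ lie in $\cF_\mu$, and so does their subgroup $\bZ$. By Fact~\ref{fact_ET}\ref{ET_Summand} and Lemma~\ref{lem_Transfinite}, $\cA_\mu\subseteq\cF_\mu$. Hence
\begin{equation}\label{eq_NoC}
\Hom(C_\nu,A)=0\quad\text{for all }A\in\cA\text{ and all }\nu.
\end{equation}

Next, $M_t\in\cA_\mu$ whenever $t\in T_\lambda$ and $\lambda\ge\mu$. This follows by induction on $\lambda$, since $M_t/M_{t\res\mu}$ is the direct sum of the groups $M_{x_\xi}$ for $\mu\le\xi<\lambda$. In particular, for any set $\cC_0\subseteq\cC$ we have $C_\lambda\in{}^\perp\cC_0$ for all large $\lambda$. But $C_\lambda\notin\cA$ by \eqref{eq_NoC}, so ${}^\perp\cC_0\ne{}^\perp\cC$.

If $t$ is live and has length less than $\mu$, then padding $t$ with zeros shows that $M_t$ is a subgroup of a generator of $\cA_\mu$. So $M_t\in\cA_\mu$ in this case too. Therefore $M_t\in\cA$ for every live $t$.

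Finally, suppose $g:A\to\bQ$ is an $\cA$-precover, and let $\mu>|A|$ be regular and infinite. For each $\nu<\mu$, the sequence $x_\mu\res\nu$ is live. The inclusion $P\subseteq\bQ$ extends to a map $M_{x_\mu\res\nu}\to\bQ$, which factors through $g$. This gives $f_\nu:M_{x_\mu\res\nu}\to A$ with $f_\nu(1)\ne0$. The value $f_\nu(1)$ is the same for unboundedly many $\nu<\mu$, and by \eqref{eq_Determined} the corresponding maps extend one another. Their union is a nonzero map $C_\mu\to A$, contradicting \eqref{eq_NoC}. This proves Theorem~\ref{thm_Ab}, and with it Theorem~\ref{thm_Subtle}.

\section{Consequences and open problems}\label{sec_Open}

Cort\'es-Izurdiaga and \v{S}aroch~\cite{CS} showed that the Gorenstein projective modules over any ring form the left class of a cotorsion pair, and obtained its completeness from strongly compact cardinals. By Theorem~\ref{thm_Main}, WVP also suffices.

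Under WVP, the class $\cA$ of Theorem~\ref{thm_NotGenerated} is a class of the form ${}^\perp\cB$ that is precovering but not deconstructible. Cox--Poveda--Trlifaj~\cite{CPT} asked for such a class in ZFC alone; we have not shown in ZFC that $\cA$ is precovering.

Theorem~\ref{thm_Subtle} is an equiconsistency. Its proof does not decide Salce's Problem in $L$ when there are subtle cardinals but Ord is not subtle.

\begin{question}
Assume $V=L$. If all cotorsion pairs of abelian groups are complete, must Ord be subtle?
\end{question}

Provided that ``Ord is subtle'' is consistent, Section~\ref{sec_Subtle} shows that no provably hereditary ring can play the role of $R_2$.

\begin{question}
Can the ring in Theorem~\ref{thm_Main} be taken to be noetherian, or a finite-dimensional algebra?
\end{question}

\begin{question}
Does the conclusion of Corollary~\ref{cor_Cogen} have large cardinal strength?
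\end{question}

\appendix

\section{An antichain from the failure of subtlety}\label{app_Antichain}

The lemma below is a form of the known observation that the club can be removed from the definition of the least subtle cardinal (compare Friedman~\cite{Friedman}). We include a proof.

\begin{lemma}\label{lem_Antichain}
Assume that $V=L$, that there is no subtle cardinal, and that Ord is not subtle. Then there is a class sequence $\langle x_\mu:\mu\ge1\rangle$, with $x_\mu:\mu\to\{1,2,3,4\}$, in which no term is an initial segment of another.
\end{lemma}
\begin{proof}
Call a family of sets $a_\mu\subseteq\mu$, indexed by some limit ordinals, \emph{incoherent} if $a_\mu\ne a_{\mu'}\cap\mu$ whenever $\mu<\mu'$. A pair $(b,c)$ of subsets of a limit ordinal is coded by the single subset $\{2\xi:\xi\in b\}\cup\{2\xi+1:\xi\in c\}$. This coding commutes with restriction to smaller limit ordinals, so we may use pairs as the $a_\mu$. All choices below are made using $<_L$.

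First, if $\delta$ is a limit ordinal or $\delta=\Ord$, there is a club $D\subseteq\delta$ and an incoherent family $\langle d_\mu\rangle$ indexed by the limit ordinals in $D$. If $\delta$ is regular and uncountable, or is $\Ord$, this is our hypothesis. If $\cf\delta=\omega$, let $D$ be a cofinal $\omega$-sequence of successor ordinals. Otherwise, let $D$ have order type $\cf\delta$ and minimum above $\cf\delta$, and put $d_\mu=\{\operatorname{otp}(D\cap\mu)\}$.

By recursion on $\delta$, and finally for $\delta=\Ord$, we define an incoherent family $\langle a^\delta_\mu\rangle$ indexed by all limit ordinals $\mu<\delta$. If $\delta=\gamma+1$, put $a^\delta_\mu=(\emptyset,a^\gamma_\mu)$ for limit $\mu<\gamma$, and put $a^\delta_\gamma=(\{0\},\emptyset)$ if $\gamma$ is a limit. If $\delta$ is a limit or is $\Ord$, take $D$ and $\langle d_\mu\rangle$ as above, and put
\[
a^\delta_\mu=
\begin{cases}
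(\emptyset,\ d_\mu)&\text{if }\mu\in D,\\
\big(\sup(D\cap\mu)+1,\ a_\mu^{\min(D\setminus\mu)}\big)&\text{if }\mu\notin D.
\end{cases}
\]
In the second case, the first coordinate is a nonempty proper initial segment of $\mu$. Suppose $\mu<\mu'$ and $a^\delta_\mu=a^\delta_{\mu'}\cap\mu$. The first coordinates show that $\mu$ and $\mu'$ either both lie in $D$, or lie in the same gap of $D$. In either case the second coordinates contradict incoherence.

For limit $\mu$, let $x_\mu$ take the value $1$ on $a^{\Ord}_\mu$ and the value $2$ elsewhere. Let $x_{\nu+1}$ consist of $\nu$ many $3$'s followed by a single $4$.
\end{proof}

\end{document}
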